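# Sharp Ramsey bounds for non-expanding graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $n$-vertex graph $H$ of bounded degree and sublinear bandwidth satisfies $R(H)\le(\chi(H)+o(1))n$, which is best possible. We also prove that every large planar graph, with no restriction on its degrees, satisfies $R(H)\le 11.25n$. These results settle two conjectures of Allen, Brightwell and Skokan. A third conjecture of theirs, on powers of paths, is shown to hold asymptotically for every power, although its additive term is wrong by an exponential amount. Finally, the optimal linear constant for large $K_h$-minor-free graphs is $2^{h-2}+O(h^2\log h)$, and large $d$-degenerate graphs in any class with strongly sublinear separators satisfy $R(H)\le 2^{d+O(\log d)}n$.

## 1. Introduction

Let $R(G,H)$ be the least $N$ such that every red/blue colouring of $K_N$ contains a red $G$ or a blue $H$, and put $R(H)=R(H,H)$. Let $\sigma(H)$ be the least size of a colour class in a proper $\chi(H)$-colouring. Burr observed that a connected $n$-vertex graph satisfies
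$$R(H)\ge(\chi(H)-1)(n-1)+\sigma(H).\tag{1}$$
He conjectured equality for large graphs of bounded maximum degree $\Delta$ (see [1]). Graham, Rödl and Ruciński [12] disproved this using expanders. The worst case is now known to be $2^{\Theta(\Delta)}n$, the upper bound being due to Draganić and Sudakov [10].

### Previous results

Allen, Brightwell and Skokan [1] asked what happens without expansion. For bounded degree and bandwidth $o(n)$ they proved $R(H)\le(2\chi(H)+4)n$. They conjectured the following for large $n$.

* **(A)** These graphs satisfy $R(H)\le(\chi(H)+C)n$, perhaps with $C$ arbitrarily small.
* **(B)** The $k$th power of a path satisfies $R(P_n^k)=(k+1)n-2k$ when $k\ge2$ and $k+1$ divides $n$.
* **(C)** Every planar graph satisfies $R(H)\le12n$.

The bipartite case of (A) follows from work of Mota, Sárközy, Schacht and Taraz [16]. Allen, Mergoni Cecchelli, Roberts and Skokan [2] proved the sharp form of (A) for graphs with a balanced 3-colouring. They also showed that $R(P_{3t}^2)=9t-3$, one more than (B) predicts. For $\chi\ge4$ I know of no removal of the factor 2.

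Planar graphs have linear Ramsey numbers [5], but the constant recorded in [1] is about $10^{200}$. Conjecture (C) was known for bounded degree [1] and for almost all planar graphs [4].

For $d$-degenerate graphs, Sudakov conjectured $R(H)\le2^{O(d)}n$. The best general bound is $2^{O(d\chi)}n$, due to Chen and Lin [6]. For $K_h$-minor-free graphs this gives $2^{h^{2+o(1)}}n$.

### New results

Call a graph **$(r,m)$-separable** if it has a set $S$ of at most $m$ vertices such that:

* deleting $S$ leaves components of order at most $m$;
* some proper colouring with colours $1,\dots,r+1$ uses colour $r+1$ only on $S$.

**Theorem 1.** For all $r,s\ge2$, $\Delta$ and $\gamma>0$ there is $\beta>0$ such that the following holds for large $n$. Let $G,H$ have maximum degree at most $\Delta$, with $\max(|G|,|H|)=n$. If $G$ is $(r,\beta n)$-separable and $H$ is $(s,\beta n)$-separable, then
$$R(G,H)\le(1+\gamma)\max(s|G|,\ r|H|).$$

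**Corollary 2.** Let $H$ have $n$ vertices, bounded degree and bandwidth $o(n)$.

1. $R(H)\le(\chi(H)+o(1))n$.
2. If $H$ is connected, $\chi(H)\ge3$ and $\sigma(H)=o(n)$, then $R(H)=(\chi(H)-1+o(1))n$. Thus Burr's conjecture holds asymptotically for these graphs.
3. For every $k\ge2$, both $R(P_n^k)$ and $R(C_n^k)$ equal $(k+1+o(1))n$.

This proves (A) in its strongest form and (B) asymptotically. The exact form of (B) fails by at least $2^{\Omega(k)}$.

**Proposition 3.** If $1\le q<k$ and $k+1$ divides $n$, then
$$R(P_n^k)\ge(k+1)n-2k-1+R(K_{q+1},K_{k-q+1}).$$

The next two theorems allow arbitrary degrees. The first proves (C).

**Theorem 4.** Every sufficiently large $n$-vertex planar graph satisfies $R(H)\le11.25n$.

A subgraph-closed class has **strongly sublinear separators** if, for some $c>0$, each $n$-vertex member can be split into components of order at most $2n/3$ by deleting $O(n^{1-c})$ vertices. Every proper minor-closed class has this property [3].

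**Theorem 5.** Let $\mathcal G$ be such a class and let $d\ge1$. Let $H\in\mathcal G$ have chromatic number $\chi$ and $n$ vertices, with $n$ sufficiently large.

* **(a)** If $H$ is $d$-degenerate, then $R(H)\le\big((\chi+1)2^{d-1}+\chi^2+\chi\big)n$.
* **(b)** If $\mathcal G$ is minor-closed and $K_{d+1,\ell}\notin\mathcal G$ for some $\ell$, then $R(H)\le(2^d+\chi^2+\chi)n$.

A random colouring gives $R(K_{d,n-d})\ge(2^d-o(1))n$. So (a) gives Sudakov's conjectured bound, with the optimal base 2, for large graphs in these classes.

The graph $K_{h-2,\ell}$ has no $K_h$ minor, while $K_{h-1,h-1}$ has one. Also, $K_h$-minor-free graphs have $\chi=O(h\sqrt{\log h})$ by the Kostochka–Thomason theorem. Hence (b) shows that the optimal constant for large $K_h$-minor-free graphs is $2^{h-2}+O(h^2\log h)$. Similarly, for treewidth $d$ it is $2^d+O(d^2)$. Conlon's theorem [7] gives the constant $2^d$ in the special case of books.

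We do not determine the optimal planar constant, which lies between 4 and 11.25. Sudakov's conjecture for general degenerate graphs also remains open.

### Method

We partition the host into clusters that are internally dense in red or in blue. Related partitions appear in [1, 2, 7, 9]. The factor 2 in [1] comes from discarding the clusters of one colour. The main new ingredient for Theorem 1 is Lemma 7, which charges each pair of oppositely coloured clusters to one of its two sides. The reduction to connected tilings follows Łuczak [15] and [2].

For unbounded degrees we combine ideas from the book theorem [7, 9] with arrangeability [5] and a decomposition of minor-free graphs.

We write $a\ll b$ when $a$ is sufficiently small in terms of $b$ and the constants already chosen.

## 2. Clusters

For vertex sets $X,Y$, possibly overlapping, the *red density* is the proportion of pairs in $X\times Y$ that are red edges. The *blue density* is one minus this. The pair is *$\varepsilon$-regular* if its density changes by at most $\varepsilon$ on passing to subsets of relative size at least $\varepsilon$. For large sets, the definition gives:

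**(R)** Suppose $(X,Y)$ is $\varepsilon$-regular with density $\rho$ in some colour, and $Y'\subseteq Y$ has size at least $\varepsilon|Y|$. Then all but $\varepsilon|X|$ vertices of $X$ have at least $(\rho-2\varepsilon)|Y'|$ neighbours of that colour in $Y'$.

**Lemma 6.** For all $\varepsilon>0$ and $K$ there is $\xi>0$ with the following property. Given a colouring of a large $K_N$ and a vertex partition into at most $K$ parts, there are disjoint *clusters* $V_x$, each inside one part, such that:

* $\xi N\le|V_x|\le\varepsilon N$, and the clusters cover all but $\varepsilon N$ vertices;
* each $(V_x,V_x)$ is $\varepsilon$-regular;
* for each $x$, the clusters that are not $\varepsilon$-regular with $V_x$ have total size at most $\varepsilon N$.

*Proof.* Conlon and Fox [8] proved that, for some $\lambda=\lambda(\varepsilon)>0$, every graph has a set $U$ containing at least a $\lambda$-fraction of its vertices with $(U,U)$ $\varepsilon$-regular.

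Put $\varepsilon_0=\varepsilon^2\lambda/4$. Apply Szemerédi's lemma with parameter $\varepsilon_0$ and at least $1/\varepsilon_0$ classes, refining the given partition. Use the form in which each class is irregular with at most an $\varepsilon_0$-fraction of the others.

From each class, repeatedly remove such sets $U$ until less than an $\varepsilon/2$-fraction remains. These sets are the clusters. Each contains at least an $\varepsilon\lambda/2$-fraction of its class. So two clusters from an $\varepsilon_0$-regular pair of classes are $\varepsilon$-regular. ∎

We use graphs with loops on the set of clusters. A **$k$-clique** is a tuple $(x_1,\dots,x_k)$ in which $x_ix_j$ is an edge for all $i\ne j$. A vertex with a loop may therefore be repeated.

## 3. Bounded degree

### 3.1 The tiling lemma

Two $k$-cliques $x,y$ of one colour are *adjacent* if $x_iy_j$ has that colour for all $i\ne j$. This defines *components* of $k$-cliques. Cliques that differ in at most one coordinate are adjacent.

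A component is **rich** if one of its cliques extends to a $(k+1)$-clique. In particular, a component containing a constant clique $(x,\dots,x)$ is rich. Rich components are closed under permuting coordinates, because the spare vertex lets us perform any transposition by three single-coordinate changes.

**Lemma 7.** Let $r,s\ge2$ and $\mu\ll\delta\ll\gamma,1/r,1/s$. Consider a finite vertex set with positive weights $w$ of total at least $rs+\gamma$. Suppose that:

* each vertex has a red or a blue loop;
* each pair of distinct vertices is red, blue or missing;
* the missing partners of each vertex have weight at most $\mu$.

Then there is a random red $r$-clique or a random blue $s$-clique, supported on one rich component, in which each vertex $x$ occurs at most $(1+\delta)w(x)$ times in expectation.

*Proof.* Call such a random clique a *tiling*, and suppose there is none.

**Parts.** Let $A$ and $B$ be the vertices with red and blue loops respectively. Split $A$ into the connected components of its red graph, and $B$ into those of its blue graph. On each side, group the components of weight below $\delta$ into sets with weight in $[\delta,2\delta)$, and discard a remainder of weight below $\delta$.

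This divides $A$ and $B$ into *parts* of weight at least $\delta$. A part is *large* if it has weight at least 1, in which case it is a single component. Otherwise it is *small*.

For bookkeeping, regard missing pairs inside $A$ as blue and all other missing pairs as red. Distinct parts of $A$ are then joined in blue, and distinct parts of $B$ in red.

Each random clique below uses at most one specially chosen vertex. Its other vertices are chosen independently from distinct parts, proportionally to $w$. The probability of a missing pair among all these vertices is $O_{r,s}(\mu/\delta)$. Conditioning on there being none increases expectations by a factor of at most $1+\delta$. So it suffices to obtain expected multiplicities at most $w(x)$ before conditioning. Statements about adjacency and components always refer to genuine edges.

We need one observation.

**(∗)** For distinct parts $B_1,\dots,B_r$ of $B$, all red cliques in $B_1\times\dots\times B_r$ lie in one component. If $B$ has more than $r$ parts, all red $r$-cliques with coordinates in distinct parts of $B$ lie in one rich component.

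Indeed, given two cliques in the product, we can greedily choose a third that avoids missing pairs with both. It is adjacent to both. If there is a spare part, we can extend a clique into it, or move any one coordinate into it. Such moves connect all ordered choices of $r$ parts.

**Step 1: transversals.** For $x$ in a part $P$, put
$$\nu(x)=\frac{w(x)}{\max(1,w(P))}.$$
Lay half-open intervals of lengths $\nu(P)\le1$ end to end, one for each part of $B$. Choose $\theta\in[0,1)$ uniformly and select the parts whose intervals meet $\theta+\mathbb Z$. Choose a random vertex in each selected part. The resulting set $Y$ satisfies
$$\Pr(y\in Y)=\nu(y),\qquad \lfloor\nu(B)\rfloor\le|Y|\le\lceil\nu(B)\rceil.$$
If $\nu(B)>r$, then taking $r$ members of $Y$ gives a tiling by (∗). Hence $\nu(B)\le r$, and similarly $\nu(A)\le s$.

Let $A$ have $p$ large parts and $B$ have $q$. Let $C_A,C_B$ be the unions of their small parts, and put $g=s-p$ and $h=r-q$. We have shown that
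$$w(C_A)\le g,\qquad w(C_B)\le h.\tag{2}$$

**Step 2: large parts.** Let $P$ be a large part of $A$. For $x\in P$, take the red neighbours of $x$ in $Y$ and fill up to an $r$-clique with copies of $x$. The expected number of copies is
$$e(x)=r-\nu\big(N_{\rm red}(x)\cap B\big).$$
This clique is adjacent to $(x,\dots,x)$. Since $P$ is red-connected, all these cliques lie in one rich component.

Suppose $\sum_{x\in P}w(x)/e(x)\ge1$, where division by zero gives infinity. Then we can choose $x$ with probability at most $w(x)/e(x)$, independently of $Y$, and obtain a tiling. So the sum is less than 1. Cauchy–Schwarz now gives $w(P)^2\le\sum_{x\in P}w(x)e(x)$, that is,
$$w(P)\le r-\sum_{\substack{x\in P,\ y\in B\\ xy\text{ red}}}\nu(x)\nu(y).\tag{3}$$
Symmetrically, each large part $P$ of $B$ satisfies
$$w(P)\le s-\sum_{\substack{y\in P,\ x\in A\\ xy\text{ blue}}}\nu(x)\nu(y).\tag{4}$$

**Step 3: summing.** For $z\in C_A$, let $D(z)$ be the $\nu$-weight of its blue neighbours in the large parts of $B$. For $z\in C_B$, let $D(z)$ be the $\nu$-weight of its red neighbours in the large parts of $A$.

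Sum (3) and (4) over all large parts. Each pair between a large part of $A$ and a large part of $B$ is subtracted exactly once, whatever its colour. These pairs contribute $pq$. Since $rp+sq-pq=rs-gh$, adding the weight of the small parts gives
$$rs+\gamma-2\delta\le rs-gh+\sum_{z\in C_A\cup C_B}w(z)(1-D(z)).$$
Put
$$C_A'=\{z\in C_A:D(z)\le1-\delta\},\qquad c_A=\sum_{z\in C_A'}w(z)(1-D(z)),$$
and define $c_B$ likewise. The omitted vertices contribute at most $(r+s)\delta$. Using (2), we obtain
$$c_A+c_B>gh,\qquad 0\le c_A\le g,\qquad 0\le c_B\le h.\tag{5}$$
By symmetry assume $h\le g$. If $h\ge2$ then $g+h\le gh$, contradicting (5). So $h\in\{0,1\}$.

**Step 4: the remaining cases.** Let $B_1,\dots,B_q$ be the large parts of $B$. Each $z\in C_A'$ has red neighbours of weight at least $\delta$ in every $B_j$. Choosing greedily, we find a genuine red clique $(y_1,\dots,y_q,z)$ with $y_j\in B_j$.

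Suppose $h=0$. Then $q=r$, and $C_A'\ne\varnothing$ by (5). So the component of cliques in $B_1\times\dots\times B_r$ is rich. A random vertex from each $B_j$ gives a tiling.

Suppose $h=1$. Then $q=r-1$, and (5) gives $c_A>0$, $c_B>0$ and $c_A+c_B>1$. In particular, $B$ has a small part $B_r$.

All red cliques $(y_1,\dots,y_{r-1},z)$ with $y_j\in B_j$ lie in one component: move the last coordinate into $B_r$ and apply (∗). This component contains $(z,\dots,z)$ for every $z\in C_A'$, so it is rich.

Choose $z\in C_A'\cup C_B$ with probability at most $w(z)(1-D(z))$ on $C_A'$ and at most $w(z)$ on $C_B$. This is possible because $c_A+c_B>1$. Independently choose a random $y_j\in B_j$ for each $j<r$. In $(y_1,\dots,y_{r-1},z)$, replace by $z$ each $y_j$ that is blue to $z$.

Replacements occur only when $z\in C_A'$, and then the resulting clique is adjacent to $(z,\dots,z)$. So the clique always lies in our component. A vertex $z\in C_A'$ has expected multiplicity at most
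$$w(z)(1-D(z))(1+D(z))\le w(z).$$
Every other vertex $y$ has expected multiplicity at most $w(y)$. This is a tiling, a contradiction. ∎

### 3.2 Proof of Theorem 1

Assume $\gamma\le1$ and take
$$1/n\ll\beta\ll\xi\ll\varepsilon\ll\delta\ll\gamma,1/r,1/s,1/\Delta.$$
Put $t=\max(|G|/r,|H|/s)$ and $N=\lfloor(1+\gamma)rst\rfloor$. Apply Lemma 6 to a colouring of $K_N$. Give each regular pair of clusters, including each loop, its majority colour. Irregular pairs are missing. The weights
$$w(x)=\frac{|V_x|}{(1+\gamma/2)t}$$
sum to at least $rs+\gamma$. By Lemma 7 and symmetry, we may assume there is a red tiling. Permute its coordinates uniformly at random. Each coordinate now equals $x$ with probability at most $(1+\delta)w(x)/r$.

**Assigning clusters.** Let $S$ and the colouring $c$ witness the separability of $G$. For each component $Q$ of $G-S$, independently draw a clique $x^Q$ from the tiling. Provisionally assign $v\in Q$ to $x^Q_{c(v)}$.

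The number of vertices assigned to $x$ has mean at most $(1-4\delta)|V_x|$ and variance at most $\beta n^2$. By Chebyshev's inequality, we can fix an outcome in which every $x$ receives at most $(1-3\delta)|V_x|$ vertices.

Choose a clique $x^0$ in the rich component that extends by some vertex $z$. For a constant $L=L(\xi,r)$ and each $Q$, there is a walk of cliques
$$x^0=x^1,\ x^2,\ \dots,\ x^L=x^Q.$$
Reassign a vertex $v\in Q$ at distance $j\le L$ from $S$ to $x^j_{c(v)}$. Assign $v\in S$ to $x^0_{c(v)}$, or to $z$ if $c(v)=r+1$. This is a homomorphism from $G$ to the red cluster graph.

Call the vertices within distance $L$ of $S$ *shallow*. There are at most $(\Delta+1)^L\beta n$ of them.

**Embedding.** Reserve a set $U_x\subseteq V_x$ of size $\lceil\delta|V_x|\rceil$. Embed $S$ first, and then the components one at a time.

A shallow vertex assigned to $x$ starts with candidate set $U_x$. Any other vertex assigned to $x$ receives its candidate set when its component is started, namely the unused part of $V_x\setminus U_x$. This set has size at least $\delta|V_x|$, and no neighbour of the vertex has yet been embedded.

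Embed each vertex at an unused candidate that is red to at least a third of the candidate set of each unembedded neighbour. Then restrict those sets to its red neighbourhood.

A candidate set in $V_x$ always has size at least $3^{-\Delta}\delta|V_x|$. Property (R) excludes at most $\Delta\varepsilon|V_x|$ candidates, and at most $(\Delta+1)^L\beta n$ candidates are already used. So a choice always exists. ∎

### 3.3 Lower bounds

*Proof of Proposition 3.* We extend the constructions of [1, 2]. Write $n=(k+1)t$. Take disjoint sets $A_1,\dots,A_k,B_1,\dots,B_k,C,Z$ with
$$|A_i|=(k+1-q)t-1,\qquad |B_j|=(q+1)t-1,$$
$$|C|=t-1,\qquad |Z|=R(K_{q+1},K_{k-q+1})-1.$$
Put $A=\bigcup A_i$ and $B=\bigcup B_j$, and colour as follows.

* The $A_i$ are red cliques joined in blue. The $B_j$ are blue cliques joined in red.
* $A_i$ is red to $B_j$ if $j-i\in\{1,\dots,q\}$ modulo $k$, and blue otherwise.
* $C$ is blue to $A$ and red to $B$. The set $Z$ is red to $A$ and blue to $B$.
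* $Z$ contains no red $K_{q+1}$ and no blue $K_{k-q+1}$.

Colour the remaining edges arbitrarily.

A red $K_{k+1}$ meeting $A_i$ has at least $k+1-q\ge2$ vertices in $A_i$. So if a red $P_n^k$ meets $A_i$, every set of $k+1$ consecutive vertices has that many in $A_i$. This requires $(k+1-q)t>|A_i|$ vertices.

A red $K_{k+1}$ avoiding $A$ must meet $C$. So a red $P_n^k$ avoiding $A$ requires $t>|C|$ vertices of $C$.

The argument for blue is symmetric, with $k-q$ in place of $q$. Counting the vertices gives the bound. ∎

*Proof of Corollary 2.* Deleting suitably spaced intervals from a bandwidth ordering shows that $H$ is $(\chi,o(n))$-separable. This gives part 1.

If $\sigma(H)=o(n)$, add the smallest colour class to $S$. Then $H$ is $(\chi-1,o(n))$-separable, and part 2 follows from Theorem 1 and (1).

For part 3, divide the cycle into blocks of length $k+1$ and at most $k$ blocks of length $k+2$. Colour each block $1,2,\dots$ in order. This shows that $C_n^k$ is $(k+1,o(n))$-separable. The lower bound follows from Proposition 3. ∎

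*Remark.* When $k+1$ does not divide $n$, the arXiv version of [1] states a lower bound of about $(k+2)n$ for $R(C_n^k)$, with the verification omitted. That statement is incorrect. In the colouring given there, $B_1\cup A_2\cup\dots\cup A_{k+1}$ contains a blue $C_n^k$.

## 4. Embedding graphs of unbounded degree

### 4.1 The structure of $H$

Fix a class $\mathcal G$ with strongly sublinear separators. We use two known facts.

**(F1)** For each $\theta>0$ there is $L$ such that every $n$-vertex member can be split into components of order at most $L$ by deleting at most $\theta n$ vertices. This follows by iterating separators, as in [14].

**(F2)** There is an integer $\kappa$ such that $e(F)\le\kappa|F|$ whenever $\mathcal G$ contains a graph obtained from $F$ by subdividing each edge at most once. This holds because $\mathcal G$ has bounded expansion [11].

Following [5], call a vertex order **$p$-arranged** if each vertex $v$ has at most $p$ earlier neighbours, and the later neighbours of $v$ have altogether at most $p$ neighbours earlier than $v$.

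Given an initial segment $S$, call the components of $H-S$ **pieces**. Moving a whole piece to just after $S$, keeping its internal order, preserves $p$-arrangedness. We may thus add whole pieces to $S$.

**Lemma 8.** There is $p=p(\mathcal G)$ such that, for every $H\in\mathcal G$ and $S_0\subseteq V(H)$, some $p$-arranged order has an initial segment $S\supseteq S_0$ with $|S|\le2|S_0|$.

*Proof.* Put $b=8\kappa$ and $p=4\kappa b^2$. Build the order from the back. Let $T$ be the set of unplaced vertices. We maintain that each placed vertex has at most $b$ neighbours in $T$.

Call two vertices of $T$ *linked* if they have a common placed neighbour. Let each placed vertex choose a random pair of its neighbours in $T$, if it has one. By (F2), at most $\kappa|T|$ distinct pairs are chosen. Each linked pair is chosen with probability at least $2/b^2$. So there are at most $\kappa b^2|T|/2$ linked pairs.

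Also $e(H[T])\le\kappa|T|$. Hence more than half the vertices of $T$ have at most $b$ neighbours in $T$ and are linked to at most $p$ vertices. Place such a vertex last among $T$. While $|T|>2|S_0|$, it can be chosen outside $S_0$. ∎

Suppose each piece $Q$ is given a set $Z_Q\subseteq S$ of its neighbours, called its **apexes**. The **depth** of $v\in Q$ is its distance from $S\setminus Z_Q$ in $H-Z_Q$, which may be infinite. If $v$ has depth at least 2, all its neighbours in $S$ lie in $Z_Q$.

**Lemma 9.** Suppose $\mathcal G$ is minor-closed and $K_{d+1,\ell}\notin\mathcal G$. Let $\beta>0$. Every large $n$-vertex $H\in\mathcal G$ has a $p$-arranged order, an initial segment $S$, and apex sets of size at most $d$, such that:

1. for some $L\le\beta n$, all pieces have order at most $L$ and there are at most $\beta n/L$ apexes in total;
2. at most $\beta n$ vertices lie in $S$ or have depth at most 4.

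*Proof.* Proper minor-closed classes have bounded weak colouring numbers [13]. This gives $C=C(\mathcal G)$ and an auxiliary order of $H$ with the following property. For each $v$, let $W(v)$ be the set of vertices $z$ joined to $v$ by a path of length at most 4 on which $z$ is least. Then $|W(v)|\le C$.

Put $m(z)=|\{v:z\in W(v)\}|$, so that $\sum_z m(z)\le Cn$. Let $\theta=\beta/(6C+8)$. Fix a sufficiently rapidly increasing sequence of positive integers. Among its first $\lceil C/\theta\rceil+1$ terms there are consecutive terms $t<t'$ with
$$\sum_{t<m(z)\le t'}m(z)\le\theta n.$$
Call $z$ *light* if $m(z)\le t$, *heavy* if $m(z)>t'$, and *medium* otherwise. There are at most $\theta n/t$ medium vertices and at most $Cn/t'$ heavy vertices.

By (F1), delete at most $\theta n/t$ vertices to leave components of order at most $L=L(\theta/t)$. By the choice of the sequence, $t'$ is large in terms of $t,L,\theta$. Let $S_0$ consist of the deleted, medium and heavy vertices. Lemma 8 gives an initial segment $S_1\supseteq S_0$ with $|S_1|\le6\theta n/t$. Let $Z_Q$ be the set of heavy neighbours of $Q$.

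Consider the pieces with $|Z_Q|>d$, and choose $d+1$ heavy neighbours for each. Go through these pieces, building a graph $F$ on the heavy vertices. Whenever two chosen neighbours of a piece are not yet joined in $F$, contract the piece to join them.

The graph $F$ is a minor of $H$, so at most $\kappa|F|$ pieces are used. The chosen neighbours of each other piece form a clique of $F$. There are at most $4^\kappa|F|$ such cliques, since $F$ is $2\kappa$-degenerate. Each is chosen by fewer than $\ell$ pieces, since $K_{d+1,\ell}\notin\mathcal G$.

So the pieces with $|Z_Q|>d$ contain $O_{\mathcal G}(Ln/t')\le\theta n$ vertices. Add them to $S_1$ to obtain $S$. Property 1 holds.

A vertex $v$ of depth at most 4 has a path of length at most 4 to a non-heavy vertex $z'\in S_1$, with all other vertices of the path light. The least vertex $z$ of this path lies in $W(v)\cap W(z')$. Medium choices of $z$ account for at most $\theta n$ vertices $v$. Light choices account for at most $|S_1|Ct\le6C\theta n$. Since $|S|\le7\theta n$, property 2 follows. ∎

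### 4.2 Where the separator goes

From now on $n\le N=O(n)$, and $k$ is a bounded number of colours. We take
$$1/n\ll\beta\ll\xi'\ll\varepsilon'\ll\xi\ll\varepsilon\ll\delta'\ll\delta\ll\gamma\ll1/p,\ 1/k,\ n/N.$$

A vertex of $S$ may have neighbours assigned to every cluster. To handle this we use the standard strong regularity iteration.

Apply Lemma 6 repeatedly to a colouring of $K_N$, with parameters $\varepsilon\gg\varepsilon_1\gg\xi_1\gg\varepsilon_2\gg\cdots$. Each stage refines the previous partition, keeping the leftover of each old part as a new part. Let $\rho_i(u,v)$ be the red density between the stage-$i$ parts containing $u$ and $v$. Averaging over all pairs $(u,v)$,
$$\mathbb E\rho_{i+1}^2-\mathbb E\rho_i^2=\mathbb E(\rho_{i+1}-\rho_i)^2.$$
So the right side is at most $\varepsilon^{10}$ for some $i\le\lceil\varepsilon^{-10}\rceil$.

Keep the name *clusters* for the sets of stage $i$, and call those of stage $i+1$ **cells**. Put $\xi=\xi_i$, $\varepsilon'=\varepsilon_{i+1}$ and $\xi'=\xi_{i+1}$. These take boundedly many values, so $\beta$ can be chosen in advance.

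Call a pair of vertices *good* if it lies in an $\varepsilon'$-regular pair of cells and satisfies $|\rho_{i+1}-\rho_i|\le\varepsilon$. Otherwise call it *bad*. At most $2\varepsilon^8N^2$ pairs are bad.

Declare a pair of distinct clusters irregular also when more than an $\varepsilon^2$-fraction of its vertex pairs are bad. Discard the clusters whose newly irregular partners have total size above $\varepsilon N/2$. This removes at most $4\varepsilon^5N$ vertices, so the conclusions of Lemma 6 hold with parameter $\varepsilon$.

Fix a colour. Let $\rho(x,y)$ be its density between $V_x$ and $V_y$ if the pair is regular and this density is at least $\delta$. Otherwise put $\rho(x,y)=0$. The **cluster graph** of this colour has the edges and loops with $\rho>0$. A pair may now be an edge in both colours.

**Lemma 10.** For every clique $(x_1,\dots,x_k)$ there are cells $X_i\subseteq V_{x_i}$ and a set $E$ of clusters of total size at most $\sqrt\varepsilon N$ such that:

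1. for $i\ne j$, the pair $(X_i,X_j)$ is $\varepsilon'$-regular with density at least $\delta'$;
2. if $y\notin E$ or $y=x_j\ne x_i$, then for every $Y\subseteq V_y$, all but $\sqrt{\varepsilon'}|X_i|$ vertices of $X_i$ have at least $\rho(x_i,y)|Y|-3\varepsilon|V_y|$ neighbours in $Y$.

*Proof.* Choose $v_i\in V_{x_i}$ independently and uniformly. Call $(i,y)$ *deviant* if $\rho(x_i,y)>0$ and $v_i$ forms bad pairs with more than $\varepsilon|V_y|$ vertices of $V_y$. For $y\ne x_i$ this has probability at most $\varepsilon$. Let $E$ be the set of $y$ for which some $(i,y)$ is deviant. Its expected total size is at most $2k\varepsilon N$.

With probability $1-O_k(\sqrt\varepsilon)$, all of the following hold:

* $E$ has total size at most $\sqrt\varepsilon N$;
* no $(i,x_j)$ with $x_j\ne x_i$ is deviant;
* the $v_i$ lie in pairwise $\varepsilon'$-regular cells $X_i$.

By (R), the $v_i$ span a clique with probability at least $(\delta/2)^{k^2}$. The probability that some $v_iv_j$ is an edge in a pair of cells of density below $\delta'$ is at most $k^2\delta'$. So some outcome satisfies the three conditions above and property 1.

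For property 2 we may assume $\rho(x_i,y)>0$. All but $\varepsilon|V_y|$ vertices of $V_y$ lie in cells $X'$ that are $\varepsilon'$-regular with $X_i$, with density at least $\rho(x_i,y)-\varepsilon$. For each such cell, all but $\varepsilon'|X_i|$ vertices of $X_i$ have at least
$$(\rho(x_i,y)-\varepsilon)|Y\cap X'|-2\varepsilon'|X'|$$
neighbours in $Y\cap X'$. By Markov's inequality, all but $\sqrt{\varepsilon'}|X_i|$ vertices fail only for cells of total size at most $\sqrt{\varepsilon'}|V_y|$. Summing over the other cells proves property 2. ∎

### 4.3 The embedding lemma

Put
$$w(y)=\frac{|V_y|}{(1+\gamma)n}.$$
A **load** is a nonnegative function $u$ on the clusters with $\sum_yu(y)\le1$.

**Lemma 11.** Let $H$ have $n$ vertices and a $p$-arranged order with initial segment $S$. Let some vertices outside $S$ be marked *special*. Suppose each piece has order at most $\beta n$, and at most $\beta n$ vertices are special or in $S$.

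Let $c:V(H)\to[k]$ be a proper colouring and let $(x_1,\dots,x_k)$ be a clique, called the *root*. For $v\notin S$ put
$$f_v(y)=\prod_{z\in N(v)\cap S}\rho(x_{c(z)},y).$$
Suppose that for every piece $Q$ and every load $u$ there is a homomorphism $\psi$ from $Q$ to the cluster graph, using at most $3k$ clusters, such that each $v\in Q$, with $y=\psi(v)$, satisfies one of:

* **(i)** $w(y)f_v(y)>u(y)$;
* **(ii)** $v$ is special, $f_v(y)>0$ and $w(y)>u(y)$;
* **(iii)** $v$ is special, $y=x_{c(v)}$, and $x_1,\dots,x_k$ are distinct.

Then this colour contains $H$.

*Proof.* Take $X_i$ and $E$ from Lemma 10. Reserve a set $U_y\subseteq V_y$ of size $\lceil\delta|V_y|\rceil$. Write $\Gamma(Z)$ for the common neighbourhood of the images of an embedded set $Z$.

**Embedding $S$.** Embed the vertices $v\in S$ in order, with $v$ going into $X_{c(v)}$. For each unembedded vertex $v'$, with set $Z$ of embedded neighbours, maintain the following.

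If $v'\in S$, then $\Gamma(Z)$ contains at least a $(\delta'/2)^{|Z|}$-fraction of $X_{c(v')}$.

If $v'\notin S$, then
$$|\Gamma(Z)\cap Y|\ge|Y|\prod_{z\in Z}\rho(x_{c(z)},y)-3|Z|\varepsilon|V_y|\tag{6}$$
for $Y\in\{U_y,V_y\setminus U_y\}$. We require (6) for all $y\notin E$, and also for $y=x_{c(v')}$ if the root clusters are distinct.

When $v$ is embedded, its later neighbours have at most $2^p$ different sets $Z$. So there are at most $2^p(k+2/\xi)$ conditions to preserve. By Lemma 10 and (R), each excludes at most $\sqrt{\varepsilon'}|X_{c(v)}|$ vertices. There are at least $(\delta'/2)^p|X_{c(v)}|$ candidates, of which at most $\beta n$ are used. So a choice exists.

**Embedding a piece.** Embed the pieces one at a time. Before embedding $Q$, set $u(y)=w(y)$ for $y\in E$. For other $y$, set
$$u(y)=\frac{(\text{number of used vertices in }V_y)+3\delta|V_y|}{(1+\gamma)n}.$$
This is a load, so the hypothesis supplies $\psi$. In cases (i) and (ii), $\psi(v)\notin E$.

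Give each $v\in Q$ a candidate set, writing $y=\psi(v)$ and $Z=N(v)\cap S$.

* In case (i), take the unused vertices of $\Gamma(Z)\cap(V_y\setminus U_y)$. By (6), there are at least $\delta|V_y|$.
* Otherwise take $\Gamma(Z)\cap U_y$. Here $f_v(y)\ge\delta^p$, so by (6) this set has size at least $\delta^{p+1}|V_y|/2$.

Embed $Q$ in order, so that each candidate set retains at least a $\delta/2$-fraction when a neighbour is embedded. Each set shrinks at most $p$ times. At each step, the later neighbours have at most $6k2^p$ different candidate sets. So (R) excludes at most a $6k2^p\varepsilon$-fraction of the current cluster.

At most $\beta n$ vertices of any candidate set are used. In case (i) they are images of vertices of $Q$. Otherwise they are images of special vertices or vertices of $S$. So a choice always exists. ∎

## 5. Proofs of Theorems 4 and 5

Suppose a colouring of $K_N$ has no monochromatic $H$, and use the clusters of Section 4.2. Write $\rho_R,\rho_B$ for the two functions $\rho$. On regular pairs,
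$$\rho_R+\rho_B\ge1-\delta.$$
Let $A$ be the set of clusters with internal red density at least $1/2$, and let $B$ be the rest. Clusters in $A$ have red loops, and clusters in $B$ have blue loops. Let $W$ be the total weight. By symmetry assume $w(A)\ge W/2$.

In this section $o(1)$ denotes a quantity that tends to zero with $\delta$. A single cluster has weight $o(1)$, and so do its irregular partners together.

### 5.1 Proof of Theorem 5

We may assume $k=\chi\ge2$. Let $N$ be the claimed bound, so that $W\ge N/n-1/2$.

For (a), obtain $S$ from (F1) and Lemma 8, with $|S|\le\beta n/(d+1)$. Mark as special the vertices with more than $d$ neighbours in $S$. If there are $m$ of them, degeneracy gives $(d+1)m\le d(m+|S|)$, so $m\le d|S|$.

For (b), use Lemma 9 and mark the vertices of depth at most 4. In both cases, a non-special vertex outside $S$ has at most $d$ neighbours in $S$.

**Constant roots.** Fix $x\in A$ and consider the red root $(x,\dots,x)$. Suppose that, for every load $u$, the set
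$$\{y:w(y)\rho_R(x,y)^d>u(y)\}$$
contains a red $k$-clique. Mapping the colour classes of a piece to that clique satisfies (i) or (ii) of Lemma 11, and we obtain a red $H$.

Therefore there is a set $F_x$ containing no red $k$-clique such that
$$\sum_{y\notin F_x}w(y)\rho_R(x,y)^d\le1.\tag{7}$$
A red loop gives a red $k$-clique, so $F_x\subseteq B$.

By (7), the clusters outside $F_x$ that are not blue-adjacent to $x$ have weight at most $1+o(1)$. In particular, each cluster of $A$ is blue-adjacent to all but weight $1+o(1)$ of $A$. Symmetrically, each cluster of $B$ is red-adjacent to all but weight $1+o(1)$ of $B$.

Choosing cliques greedily now gives $w(F_x)\le k-1+o(1)$. It also gives a blue clique $(x_1,\dots,x_k)$ in $A$, since $w(A)>k$.

**The blue root.** Use this clique as the root, and let $X$ be its common blue neighbourhood. For a piece $Q$, define
$$g(y)=\min_i\rho_B(x_i,y)^d\quad\text{in (a)},\qquad g(y)=\prod_{j=1}^d\rho_B(x_{i_j},y)\quad\text{in (b)}.$$
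In (b), $i_1,\dots,i_d$ lists the colours of the apexes of $Q$, padded arbitrarily. In both cases $f_v\ge g$ for every non-special $v\in Q$.

There is no blue $H$. So by Lemma 11, for some $Q$ and some load $u$, the set
$$F=\{y\in X:w(y)g(y)>u(y)\}$$
contains no blue $k$-clique. As above, $F\subseteq A$ and $w(F)\le k-1+o(1)$.

Put $Y=X\setminus(F\cup F_{x_1}\cup\dots\cup F_{x_k})$. For each $i$, the set $F_{x_i}$ and the blue non-neighbours of $x_i$ together have weight at most $k+o(1)$. Hence
$$W\le w(Y)+k^2+k-1+o(1).\tag{8}$$
By construction,
$$\sum_{y\in Y}w(y)g(y)\le1,\qquad \sum_{y\in Y}w(y)\rho_R(x_i,y)^d\le1\quad(i\in[k]).\tag{9}$$

For (a), apply $(1-t)^d+t^d\ge2^{1-d}$ with $t=\max_i\rho_R(x_i,y)$. For $y\in Y$ this gives
$$g(y)+\sum_i\rho_R(x_i,y)^d\ge2^{1-d}-o(1).$$
By (9), $w(Y)\le(k+1)2^{d-1}+o(1)$.

For (b), use the following inequality of Conlon, Fox and Wigderson [9]: for all $t_1,\dots,t_d\in[0,1]$,
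$$\prod_{j=1}^d(1-t_j)+\frac1d\sum_{j=1}^dt_j^d\ge2^{1-d}.$$
Taking $t_j=\rho_R(x_{i_j},y)$ and using (9) gives $w(Y)\le2^d+o(1)$.

In both cases (8) gives $W\le N/n-1+o(1)$, a contradiction. ∎

### 5.2 Proof of Theorem 4

Let $N=\lfloor11.25n\rfloor$. With $\gamma$ small enough, $w(A)\ge5.62$. Apply Lemma 9 with $d=2$ and with $\beta/4$ in place of $\beta$.

**Colouring $H$.** For each pair $\{z,z'\}$ that occurs as an apex set, choose one piece with these apexes. Choose a shortest $z$–$z'$ path among those with nonempty interior contained in this piece. Replace the path by the edge $zz'$.

The resulting graph is a minor of $H$, so the Four Colour Theorem colours it with $1,2,3,4$. The deleted interiors are induced paths in different pieces. Colour them with 5 and 6.

By planarity there are at most $3\beta n/(4L)$ apex pairs. So the chosen pieces contain at most $3\beta n/4$ vertices. Add them to $S$.

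We now have a proper 6-colouring of $H$. Every remaining piece and its apexes use only colours $1,\dots,4$, and two apexes of the same piece have different colours. Mark the vertices of depth at most 4 as special.

**Red.** Suppose some $x\in A$ satisfies $\sum_{y\in A}w(y)\rho_R(x,y)^2>1$. Then for every load $u$, some $y\in A$ has $w(y)\rho_R(x,y)^2>u(y)$. Use the root $(x,\dots,x)$ and map the whole piece to $y$. Lemma 11 gives a red $H$. Hence
$$\sum_{y\in A}w(y)\rho_R(x,y)^2\le1\qquad\text{for every }x\in A.\tag{10}$$

**Blue.** By (10), each cluster of $A$ is blue-adjacent to all but weight $1+o(1)$ of $A$. So $A$ contains a blue clique $(x_1,\dots,x_6)$ of distinct clusters. We use it as the root.

Fix a piece $Q$ and a load $u$. By symmetry among the first four colours, assume that the apex colours of $Q$ lie in $\{1,2\}$.

For any $X\subseteq A$, the identity
$$(1-a)(1-b)+\tfrac12(a^2+b^2)=\tfrac12+\tfrac12(1-a-b)^2$$
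and (10) give
$$\sum_{y\in X}w(y)\rho_B(x_1,y)\rho_B(x_2,y)\ge\tfrac12w(X)-1-o(1).\tag{11}$$
For $i\in\{1,2\}$, Cauchy–Schwarz and (10) give
$$\sum_{y\in X}w(y)\rho_B(x_i,y)\ge w(X)-\sqrt{w(X)}-o(1).\tag{12}$$
The right side of (11) exceeds 1 when $w(X)\ge4.62-o(1)$. The right side of (12) exceeds 1 when $w(X)\ge2.62-o(1)$, because $2.62-\sqrt{2.62}>1.001$.

Choose $y_3,y_4,y_1,y_2\in A$ in this order, each blue-adjacent to those already chosen. The available sets have weights at least $5.62$, $4.62$, $3.62$ and $2.62$, up to $o(1)$. By (11) and (12) we can ensure that
$$w(y_j)\rho_B(x_1,y_j)\rho_B(x_2,y_j)>u(y_j)\quad(j=3,4),$$
$$w(y_1)\rho_B(x_2,y_1)>u(y_1),\qquad w(y_2)\rho_B(x_1,y_2)>u(y_2).$$
The common blue neighbours of $x_1,x_2,x_4,y_4$ in $A$ have weight greater than 1. Choose one of them, $z$, with $w(z)>u(z)$.

Define $\psi$ on $Q$ by the following table.

| depth | colour 1 | colour 2 | colour 3 | colour 4 |
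|---|---|---|---|---|
| 1 | $x_1$ | $x_2$ | $x_3$ | $x_4$ |
| 2 | $x_1$ | $x_2$ | $z$ | $x_4$ |
| 3 | $x_1$ | $x_2$ | $z$ | $y_4$ |
| 4 | $x_1$ | $x_2$ | $y_3$ | $y_4$ |
| at least 5 | $y_1$ | $y_2$ | $y_3$ | $y_4$ |

Each row is a blue clique, and consecutive rows are adjacent in the sense of Section 3.1. Neighbouring vertices of $Q$ belong to the same row or to consecutive rows. So $\psi$ is a homomorphism.

The entries $x_j$ satisfy condition (iii) of Lemma 11. For every other entry, the vertex has depth at least 2, so its neighbours in $S$ are apexes of $Q$ whose colours differ from its own. Hence the entries $z$ satisfy (ii), and the entries $y_j$ satisfy (i). Lemma 11 gives a blue $H$, a contradiction. ∎
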